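\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Eigenvalues and nodal points of the sloshing problem on plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sloshing problem on a simply connected plane domain whose free surface is an interval. We prove the conjecture that all eigenvalues are simple, and we show that the $n$th eigenfunction has exactly $n$ zeros on the free surface. The proof treats the endpoints of the free surface as cylindrical ends and follows the associated scattering phase. By matching the two ends we then obtain the Fox--Kuttler eigenvalue asymptotics for all corner angles in $(0,\pi)$. We also show that a channel with a bottom of arbitrary shape has no trapped modes and never reflects a wave totally.
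\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Call a bounded, simply connected Lipschitz domain $W\subset\{(x,y):y<0\}$ a \emph{tank} if its boundary contains the segment $F=(0,L)\times\{0\}$, the free surface. Let $\Gamma=\partial W\setminus\overline F$ be the bottom, and consider the sloshing problem
\begin{equation}\label{slosh}
\Delta u=0\ \text{ on }W,\qquad u_y=\lambda u\ \text{ at }F,\qquad \partial_\nu u=0\ \text{ at }\Gamma,
\end{equation}
in the weak sense in $H^1(W)$. Its eigenvalues, repeated according to multiplicity, form a sequence $0=\lambda_0<\lambda_1\le\lambda_2\le\dots\to\infty$. They are the eigenvalues of a nonlocal operator on the interval $F$, so Sturm's theory does not apply. It is a long-standing conjecture that they are nevertheless all simple; see \cite{KKM,GP,LPPS}. Our main result proves this, together with the oscillation theorem.

\begin{theorem}\label{thmsimple}
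For every tank, all eigenvalues of \eqref{slosh} are simple. An eigenfunction $u_n$ belonging to $\lambda_n$ has nonzero limits at both endpoints of $F$. It has exactly $n$ zeros on $F$, and $\partial_xu_n\ne0$ at each of them.
\end{theorem}

Since the index of an eigenvalue can now be read off from its eigenfunction, we can determine the second term of the eigenvalue asymptotics under weak hypotheses.

\begin{theorem}\label{thmasymp}
Suppose that $\Gamma$ has a tangent ray at each endpoint of $F$, and that the interior angles $\alpha_-,\alpha_+$ of $W$ there lie in $(0,\pi)$. Then
\begin{equation}\label{FKformula}
\lambda_nL=\pi\Big(n+\frac12\Big)-\frac{\pi^2}{8}\Big(\frac1{\alpha_-}+\frac1{\alpha_+}\Big)+o(1),\qquad n\to\infty .
\end{equation}
\end{theorem}

The argument behind Theorem \ref{thmsimple} also applies to an infinite free surface. Call a simply connected Lipschitz domain $W\subset\{y<0\}$ a \emph{channel} if its boundary contains $F=\R\times\{0\}$ and if, outside a bounded set, it consists of two half strips $\{\pm x>X,\ -h_\pm<y<0\}$. The bottom need not be a graph. For $\lambda>0$ we consider weak solutions of \eqref{slosh} which are in $H^1$ on bounded subsets of $W$ and remain bounded as $|x|\to\infty$. By separation of variables they have the form
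\begin{equation}\label{farfield}
u=(a_\pm e^{i\kappa_\pm x}+b_\pm e^{-i\kappa_\pm x})\cosh\kappa_\pm(y+h_\pm)+o(1),\qquad x\to\pm\infty,
\end{equation}
where $\kappa_\pm\tanh\kappa_\pm h_\pm=\lambda$.

\begin{theorem}\label{thmchannel}
Let $W$ be a channel and $\lambda>0$. If $a_-=b_-=0$, or if $a_+=b_+=0$, then $u\equiv0$. In particular there are no trapped modes, the scattering problem has at most one solution, and the transmission coefficient never vanishes.
\end{theorem}

Our method comes from the work of Grieser and Jerison \cite{GJ} on Dirichlet eigenfunctions of a long rectangle with a perturbed end. They solve the equation on a domain with a cylindrical end, where a solution is a linear function times the lowest transversal mode, up to an exponentially small error. The linear function defines a scattering phase. Its first variation is computed by Green's formula, and matching it with a one-dimensional wave locates the eigenvalues and the nodal line.

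We use this idea twice. A conformal map turns a tank into a strip with two cylindrical ends. The resulting phase counts both eigenvalues and zeros, which gives Theorem \ref{thmsimple} in Section \ref{secphase}. For large $n$ the free surface is long compared with the wavelength, and matching the two corners gives Theorem \ref{thmasymp} in Section \ref{secasymp}. In \cite{GJ} a solution is determined by its linear part because of a positivity property which holds at the bottom of the spectrum. We need this at every frequency, and we obtain it in Section \ref{secstrip} from Bieberbach's inequality and a Rellich identity. Theorem \ref{thmchannel} is deduced in Section \ref{secchannel}.

Nodal lines of sloshing modes were studied by Kuttler \cite{Kut}. Kozlov, Kuznetsov and Motygin \cite{KKM} showed that, contrary to a claim in \cite{Kut}, a nodal line can have both ends on $F$; they also proved that $\lambda_1$ is simple. Courant's theorem only bounds the number of sign changes on $F$ by $2n$. Formula \eqref{FKformula} goes back to a conjecture of Fox and Kuttler \cite{FK}. Levitin, Parnovski, Polterovich and Sher \cite{LPPS} proved it for acute angles, and for right angles under an additional local condition. For these tanks they deduced that all but finitely many eigenvalues are simple. They also use the sloping beach solutions that appear in Section \ref{secasymp}, and for straight corners they obtain a rate of convergence, which we do not. To our knowledge, simplicity of the whole spectrum and \eqref{FKformula} for general obtuse angles have remained open.

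The uniqueness theorems for channels that we know of restrict the bottom or the frequency; see \cite{Kre,VM,SU} and the book \cite{KMV}. Conformal mapping to a strip and integral identities with multipliers are classical in that subject. Trapped modes can occur once bodies are placed in the fluid \cite{Mc1,Mc2}. Proposition \ref{propkey}(1) below is similar in spirit to the monotonicity argument of Frank, Lenzmann and Silvestre \cite{FLS} for fractional Schr\"odinger operators with monotone radial potentials.

\section{Solutions on the infinite strip}\label{secstrip}

Write $\zeta=s+it$, and let $S=\{-\pi<t<0\}$ and $\tilde S=\{|t|<\pi\}$. If $W$ is a tank or a channel, the union $\tilde W$ of $W$, $F$ and the mirror image of $W$ is simply connected. Let $g:\tilde S\to\tilde W$ be a conformal map with $g(0)\in F$ and $g'(0)>0$. By uniqueness of the Riemann map, $g$ commutes with complex conjugation. So it maps $\R$ increasingly onto $F$, and $S$ onto $W$. The Dirichlet integral is conformally invariant, so \eqref{slosh} becomes
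\begin{equation}\label{P}
\Delta u=0\ \text{ on }S,\qquad u_t=q'(s)u\ \text{ at }t=0,\qquad u_t=0\ \text{ at }t=-\pi,
\end{equation}
with $q=\lambda g$. Weak solutions of \eqref{P} are smooth on $\overline S$. We take them to be real and write $u(s)$ for $u(s,0)$.

We call $q$ \emph{admissible} if it is holomorphic and injective on $\tilde S$, real with $q'>0$ on $\R$, and $q(\tilde S)$ is not the complement of a ray. Examples are $\lambda g$ for $\lambda>0$, and $e^{\theta\zeta}$ for $0<\theta<1$. The reflection $s\mapsto-s$ replaces $q$ by the admissible function $-q(-\zeta)$, so every statement below has a mirror image. Put
\[
M(s)=\sup\{|u(s',t)|:\ |s'-s|\le1,\ -\pi\le t\le0\}.
\]

\begin{proposition}\label{propkey}
Let $q$ be admissible and let $u$ solve \eqref{P}.
\begin{enumerate}
\item If $e^{-s}(1+q')M^2\to0$ both as $s\to\infty$ and as $s\to-\infty$, then $u\equiv0$.
\item If $e^{-|s|}(1+q')M^2\to0$ as $|s|\to\infty$ and $u\not\equiv0$, then all zeros of $s\mapsto u(s)$ are simple.
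\end{enumerate}
\end{proposition}

The shape of the domain enters only through the following inequality.

\begin{lemma}\label{lembieb}
If $q$ is admissible then $|q''|<q'$ on $\R$.
\end{lemma}

\begin{proof}
For $s\in\R$ the function
\[
q\Big(s+2\log\frac{1+z}{1-z}\Big)=q(s)+4q'(s)z+8q''(s)z^2+\dots
\]
is injective on the unit disk. Bieberbach's inequality $|a_2|\le2$ gives $|q''(s)|\le q'(s)$. Equality holds only for a rotated Koebe function, whose image is the complement of a ray; see \cite{Pom}.
\end{proof}

Koebe's distortion theorem and Cauchy's estimates also give
\begin{equation}\label{koebe}
|q'(s+it)|\ge q'(s)/C,\qquad |q^{(j)}(s+it)|\le C_jq'(s)\qquad(|t|\le\pi/4,\ j\ge1),
\end{equation}
with absolute constants. We apply the local estimates for the Robin problem at the scale $(1+q'(s))^{-1}$, and the interior estimates after an even reflection across $t=-\pi$. This yields
\begin{equation}\label{grad}
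\begin{gathered}
|\nabla u(s,t)|\le C\min\{1+q'(s),|t|^{-1}\}\,M(s),\\
\int_{-\pi}^0|\nabla u(s,t)|^2\,dt\le C(1+q'(s))M(s)^2 ,
\end{gathered}
\end{equation}
where the second line follows from the first.

\begin{proof}[Proof of Proposition \ref{propkey}]
The function $\Phi=u_s-iu_t$ is holomorphic. It is real at $t=-\pi$, and
\[
\im\Phi^2=-2u_su_t=-q'\,(u^2)_s\qquad\text{at }t=0 .
\]
If $u$ vanishes identically at $t=0$, then so does $u_t$, and $u\equiv0$.

(1) Integrate $e^{-\zeta}\Phi^2$ around the rectangle $[-R,R]\times[-\pi,0]$ and take imaginary parts. The lower side contributes nothing. By \eqref{grad}, the contributions of the vertical sides tend to zero as $R\to\infty$. Hence $\int_{-R}^Re^{-s}q'(u^2)_s\,ds\to0$. We integrate by parts; the boundary terms tend to zero by hypothesis. Therefore
\[
\int_\R e^{-s}(q'-q'')\,u(s)^2\,ds=0,
\]
and Lemma \ref{lembieb} gives $u\equiv0$.

(2) After a translation, assume $u(0)=0$. Then also $u_t(0,0)=0$. Now integrate $\Phi^2/\sinh\zeta$ counterclockwise around the same rectangle. The function $1/\sinh\zeta$ is real on both horizontal sides. Its only poles in $\overline S$ are $0$ and $-i\pi$, with residues $1$ and $-1$. Both lie on the contour, so the principal value of the integral is $\pi i(\Phi(0)^2-\Phi(-i\pi)^2)$. Taking imaginary parts and letting $R\to\infty$, we get
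\[
\int_\R\frac{q'\,(u^2)_s}{\sinh s}\,ds=\pi\big(u_s(0,0)^2-u_s(0,-\pi)^2\big).
\]
Since $u^2$ vanishes to second order at $0$, we may integrate by parts on each half line. This gives
\begin{equation}\label{sinhid}
\pi u_s(0,0)^2=\pi u_s(0,-\pi)^2+\int_\R\frac{q'\cosh s-q''\sinh s}{\sinh^2s}\,u(s)^2\,ds .
\end{equation}
The integral is positive by Lemma \ref{lembieb}.
\end{proof}

Next we describe solutions at an end where $q'$ decays. We use the kernel
\[
k(\zeta)=-\frac1\pi\log|1-e^\zeta| .
\]
It is harmonic on $S$, with $k_t=0$ at $t=-\pi$ and $k_t=\delta_0$ at $t=0$. It satisfies
\begin{equation}\label{kernel}
k(\zeta)=-\frac s\pi+k(-\zeta),\qquad \sup_t\int_\R|k(s+it)|e^{-\delta s}\,ds<\infty\quad(0<\delta<1).
\end{equation}

\begin{lemma}\label{lemend}
Let $q$ be admissible, with $q'(s)\le C_0e^{\beta s}$ for $s\le1$, where $0<\beta<1$. Let $u$ be a polynomially bounded solution of \eqref{P}.
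\begin{enumerate}
\item There are numbers $A,B$ such that $u=A+Bs+O(e^{\delta s})$ as $s\to-\infty$, for every $\delta<\beta$.
\item If $|u|\le1$, then $B=0$ and $|u-A|\le Ce^{\beta s}$ for $s\le0$, where $C$ depends only on $C_0$ and $\beta$.
\item If $A=B=0$, and $q'=O(e^{\theta s})$ as $s\to+\infty$ for some $\theta<1$, then $u\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $q'(s)u(s)=O(e^{\delta s})$ for $s\le1$, where $0<\delta<1$. By \eqref{kernel},
\[
v(\zeta)=\int_{-\infty}^1k(\zeta-\sigma)q'(\sigma)u(\sigma)\,d\sigma=O(e^{\delta s}).
\]
On $\{s<1\}$ the difference $u-v$ is harmonic, is polynomially bounded, and satisfies the Neumann condition on both sides. So it equals $A+Bs+\sum_{j\ge1}c_je^{js}\cos jt$. For $s\le0$ the series is bounded by $Ce^s\sup_t|(u-v)(\frac12,t)|$. Thus $u=A+Bs+O(e^{\delta s})$. This proves (1), and with $\delta=\beta$ it proves (2).

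If $A=B=0$, then $u=O(e^{\delta s})$ implies $q'u=O(e^{(\delta+\beta)s})$, and the argument can be repeated. After finitely many steps we have $u=O(e^{3s/4})$ as $s\to-\infty$. Now Proposition \ref{propkey}(1) applies.
\end{proof}

\section{Scattering phase and nodal points}\label{secphase}

In this section we prove Theorem \ref{thmsimple}. Let $W$ be a tank and put $w=g'|_\R$. The endpoints of $F$ do not belong to $\tilde W$, so Koebe's theorem gives $w\le C\min\{g,L-g\}$. The Riemann map of the disk onto the Lipschitz domain $W$ is H\"older continuous up to the boundary \cite{Pom}. Hence
\begin{equation}\label{wdecay}
w(s)\le Ce^{-2\beta|s|}\qquad\text{for some }\beta\in(0,\tfrac12).
\end{equation}

The following is the analogue of the scattering solution of \cite{GJ}.

\begin{proposition}\label{propU}
\mbox{}
\begin{enumerate}
\item For each $\lambda\ge0$, problem \eqref{P} with $q=\lambda g$ has a unique polynomially bounded solution $U_\lambda$ which tends to $1$ as $s\to-\infty$. It depends continuously on $\lambda$ in $C^1_{\rm loc}(\overline S)$.
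\item There are real analytic functions $A(\lambda),B(\lambda)$ without common zeros such that
\[
U_\lambda=1+r\quad(s\le0),\qquad U_\lambda=A-Bs+r\quad(s>0),
\]
where $|r|+|\nabla r|\le Ce^{-\beta|s|}$, locally uniformly in $\lambda$.
\item The phase $\gamma(\lambda)=\arg(A+iB)$, chosen continuous with $\gamma(0)=0$, satisfies
\begin{equation}\label{variation}
\gamma'(\lambda)=\frac1{\pi(A^2+B^2)}\int_\R w(s)\,U_\lambda(s)^2\,ds>0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $\lambda=0$ the solution is $U_0=1$. For $\lambda>0$, uniqueness follows from Lemma \ref{lemend}(3).

Let $\mathcal X$ be the Banach space of continuous functions $v$ on $\R$ with $v(s)=o(s^2)$ at infinity, normed by $\sup|v|/(1+s^2)$. Put
\[
Kv(\zeta)=\int_\R k(\zeta-\sigma)w(\sigma)v(\sigma)\,d\sigma .
\]
For $v$ in the unit ball, the functions $Kv$ are locally equicontinuous and bounded by $C(1+|s|)$. So $K$ is a compact operator on $\mathcal X$. By \eqref{kernel} and \eqref{wdecay}, $Kv=O(e^{\beta s})$ as $s\to-\infty$.

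If $v=\lambda Kv$ on $\R$ with $\lambda>0$, then $\lambda Kv$ solves \eqref{P} and tends to zero as $s\to-\infty$. It vanishes by Lemma \ref{lemend}(3). Hence $I-\lambda K$ is invertible for all $\lambda\ge0$, and $v_\lambda=(I-\lambda K)^{-1}1$ is real analytic in $\lambda$. We set $U_\lambda=1+\lambda Kv_\lambda$. Continuity in $C^1_{\rm loc}$ follows from elliptic estimates.

(2) The first identity in \eqref{kernel} gives the expansion for $s>0$, with
\[
A=1+\frac\lambda\pi\int_\R\sigma\,wU_\lambda\,d\sigma,\qquad B=\frac\lambda\pi\int_\R wU_\lambda\,d\sigma .
\]
The bound on $r$ follows from the second part of \eqref{kernel}. The bound on $\nabla r$ then follows from elliptic estimates, since $r$ is harmonic and its Neumann data $\lambda wU_\lambda$ are $O(e^{-\beta|s|})$ in $C^1$. We have $A(0)=1$. For $\lambda>0$, the equations $A=B=0$ would contradict the mirror image of Lemma \ref{lemend}(3).

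(3) Green's formula for $U_\lambda$ and $U_\mu$ on $\{|s|<R\}$ gives, as $R\to\infty$,
\[
(\mu-\lambda)\int_\R wU_\lambda U_\mu\,ds=\pi\big(A(\lambda)B(\mu)-A(\mu)B(\lambda)\big).
\]
Divide by $\mu-\lambda$ and let $\mu\to\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsimple}]
Let $u$ be an eigenfunction with eigenvalue $\lambda>0$, transplanted to $S$. Its Dirichlet integral is finite, so its $L^2$ norms on unit boxes are $O(1+|s|^{1/2})$. By elliptic estimates $u$ satisfies the same bound pointwise. Lemma \ref{lemend}(1) and its mirror image then show that $u$ has finite limits at both ends. By Lemma \ref{lemend}(3), $u$ is a nonzero multiple of $U_\lambda$, and so $B(\lambda)=0$.

Conversely, if $B(\lambda)=0$, then $U_\lambda$ is bounded and its gradient decays exponentially. It therefore defines an element of $H^1(W)$, which is a weak solution of \eqref{slosh}. Thus the eigenvalues are the zeros of $B$, and all of them are simple. By \eqref{variation},
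\[
\gamma(\lambda_n)=n\pi .
\]
The limits of $U_{\lambda_n}$ at the two ends are $1$ and $A(\lambda_n)\ne0$.

Let $Z(\lambda)$ be the number of zeros of $s\mapsto U_\lambda(s)$. They are simple by Proposition \ref{propkey}(2). Fix $\lambda_*\ge0$, choose $R$ large, and let $\lambda$ be close to $\lambda_*$. There are no zeros in $s\le-R$. The number of zeros in $[-R,R]$ does not depend on $\lambda$, by simplicity of the zeros and continuity in $C^1$. If $B(\lambda_*)\neq0$, there are no zeros in $s\ge R$ either.

Suppose that $B(\lambda_*)=0$. Then we may assume $|r|<|A|/2$ for $s\ge R$, so a zero in this range satisfies $\frac12<Bs/A<\frac32$. By \eqref{variation}, $B/A=\tan\gamma$ has the sign of $\lambda-\lambda_*$. So there is no such zero for $\lambda\le\lambda_*$. For $\lambda$ slightly larger than $\lambda_*$, the function $U_\lambda$ changes sign on the interval $[A/(2B),3A/(2B)]$. It is strictly monotone there, because
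\[
|r_s|\le Ce^{-\beta A/(2B)}<|B| .
\]
Hence there is exactly one zero in $s\geq R$.

We conclude that $Z$ is constant on each interval $(\lambda_n,\lambda_{n+1}]$ and increases by one just after each $\lambda_n$. Since $Z(0)=0$, we get $Z(\lambda_n)=n$.
\end{proof}

\begin{remark}
The number $A/B=\cot\gamma$ plays the role of the shift $a(\phi)$ in \cite{GJ}. Each new zero enters from the cylindrical end, close to $s=A/B$. The theorem does not say where the nodal lines go inside $W$, so it is consistent with the examples in \cite{KKM}.
\end{remark}

\section{Asymptotics of the eigenvalues}\label{secasymp}

We prove Theorem \ref{thmasymp} by matching. Away from the corners, the trace of an eigenfunction is close to a pure wave. Near each corner, on the scale of the wavelength, the eigenfunction is close to a solution in an infinite sector. Matching determines $\lambda_nL$ modulo $\pi$, and Theorem \ref{thmsimple} determines the multiple of $\pi$.

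\subsection{The outer region}
For a solution of \eqref{P} define the complex amplitude
\[
c(s)=e^{iq(s)}\Big(u(s)+i\,\frac{u_s(s)}{q'(s)}\Big).
\]
Then $u(s)=\re\big(c(s)e^{-iq(s)}\big)$.

\begin{lemma}\label{lemouter}
Let $q$ be admissible and let $u$ solve \eqref{P}, with $|u|\le1$. If $q'\ge1$ on $[s_1,s_2]$, then
\[
|c(s_2)-c(s_1)|\le C\Big(\frac1{q'(s_1)}+\frac1{q'(s_2)}+\int_{s_1}^{s_2}\frac{ds}{q'}\Big),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $f=u+iv$ be holomorphic on $S$, with $v=0$ at $t=-\pi$. Following Lewy \cite{Lew}, consider $H=f'+iq'f$. At $t=0$ we have $\im H=-u_t+q'u=0$, so $H$ extends to $\tilde S$ by reflection.

By \eqref{grad}, $f$ and $f'$ are bounded by an absolute constant at $t=-\pi/4$. Hence \eqref{koebe} gives $|H|\le C(1+q'(s))$ on the lines $t=\pm\pi/4$. Between these lines $H$ grows at most exponentially, again by \eqref{grad}. Lemma \ref{lembieb} gives $q'(s)\le q'(s_0)e^{|s-s_0|}$ for every $s_0$. The Phragm\'en--Lindel\"of principle for $H(\zeta)/\cosh(\zeta-s_0)$ therefore shows that
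\[
|H(\zeta)|\le C(1+q'(s_0))\qquad\text{for }|\zeta-s_0|\le\pi/4 .
\]
Put $G=H/q'$. By \eqref{koebe} and Cauchy's estimates, $|G'|+|G''|\le C$ at every real point where $q'\geq1$.

On the real axis, $G=u_s/q'-v$ and $v_s=-q'u$. Hence
\[
c'=ie^{iq}\big((u_s/q')_s+q'u\big)=ie^{iq}G'=(e^{iq})'\,G'/q' .
\]
Integrate by parts, and use $|(G'/q')'|\le C/q'$.
\end{proof}

Suppose that $u(s)$ has only simple zeros and has a nonzero limit as $s\to-\infty$. We define the Pr\"ufer angle $\omega$ of $u$ to be the continuous function with
\[
u+iu_s/q'=\pm|c|e^{-i\omega},\qquad |\omega|<\pi/2\ \text{ for $s$ near }-\infty,
\]
where $\pm$ is the sign of the limit. At a zero of $u$ one has $\omega'=q'>0$. So $|\omega(s)-j\pi|<\pi/2$ if $u(s)\neq0$ and $u$ has exactly $j$ zeros to the left of $s$. Note also that $c=\pm|c|e^{i(q-\omega)}$.

\subsection{The sloping beach}
We use the following classical result of Isaacson \cite{Isa} and Peters \cite{Pet}. Let $0<\alpha<\pi$. In the sector $\{-\alpha<\arg(x+iy)<0\}$ there is a bounded harmonic function $V$ which satisfies $V_y=V$ on the positive real axis, satisfies the Neumann condition on the other side, and has
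\begin{equation}\label{peters}
V(x,0)=\cos(x-\chi_\alpha)+o(1)\quad(x\to\infty),\qquad \chi_\alpha=\frac\pi4-\frac{\pi^2}{8\alpha}.
\end{equation}

Put $\theta=\alpha/\pi$. Composing $V$ with $e^{\theta\zeta}$ gives a solution $V_\theta$ of \eqref{P} for $q=e^{\theta\zeta}$. By Lemma \ref{lemend}, $V_\theta$ has a nonzero limit as $s\to-\infty$, and every bounded solution is a multiple of $V_\theta$. By Proposition \ref{propkey}(2) its zeros are simple, so it has a Pr\"ufer angle $\omega_\theta$. By Lemma \ref{lemouter} its amplitude converges as $s\to\infty$, and by \eqref{peters} the limit is $e^{i\chi_\alpha}$. Therefore
\[
\chi(\theta)=\lim_{s\to\infty}\big(e^{\theta s}-\omega_\theta(s)\big)
\]
exists, and $\chi(\theta)\equiv\chi_\alpha$ modulo $\pi$.

\begin{lemma}\label{leminner}
Let $q_j$ be admissible functions converging to $e^{\theta\zeta}$ locally uniformly on $\tilde S$, where $0<\theta<1$. Suppose that $q_j'\le C_0e^{\beta s}$ for $s\le1$, with fixed $C_0$ and $\beta\in(0,1)$. Let $u_j$ be corresponding solutions of \eqref{P}, with $|u_j|\le1$ and with Pr\"ufer angles $\omega_j$.

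Then a subsequence of $u_j$ converges to $mV_\theta$, for some $m\in\R$, in $C^1_{\rm loc}(\overline S)$ and uniformly on each set $\{s\le R\}$. If $m\ne0$, then $\omega_j\to\omega_\theta$ pointwise along this subsequence.
\end{lemma}

\begin{proof}
Elliptic estimates give a subsequence which converges in $C^1_{\rm loc}$ to a bounded solution, hence to a multiple of $V_\theta$. By Lemma \ref{lemend}(2), the convergence is uniform as $s\to-\infty$.

Let $m\ne0$. For large $R_0$ and $j$, neither $V_\theta(s)$ nor $u_j(s)$ vanishes for $s\le-R_0$. So both angles lie in $(-\pi/2,\pi/2)$ there, and $\omega_j\to\omega_\theta$ there. On $[-R_0,R]$ the functions $u_j+i\partial_su_j/q_j'$ converge uniformly to a function without zeros, so their continuous arguments converge as well.
\end{proof}

We will also use that a bounded solution of \eqref{P} satisfies
\begin{equation}\label{maxprinc}
\sup_S|u|=\sup_{s\in\R}|u(s)| .
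\end{equation}
This is the maximum principle for bounded harmonic functions on a strip, applied after reflection across $t=-\pi$.

\begin{lemma}\label{lemchi}
We have $\chi(\theta)=\chi_{\pi\theta}$ for all $\theta\in(0,1)$.
\end{lemma}

\begin{proof}
For $\theta=\frac12$ the solution is $e^y\cos x$, and both sides vanish. Since the two sides agree modulo $\pi$, it suffices to show that $\chi$ is continuous.

Let $\theta_j\to\theta$, and apply Lemma \ref{leminner} to $u_j=V_{\theta_j}/\sup|V_{\theta_j}|$. For large $R$ and $j$, Lemma \ref{lemouter} shows that the amplitudes satisfy
\[
|c_j(s)-c_j(R)|\le Ce^{-\theta R/2}\qquad(s\ge R).
\]
If $m=0$, it follows that $u_j(s)\to0$ uniformly on $\R$, which contradicts \eqref{maxprinc}. So $m\ne0$, and $|c_j(R)|\ge|m|/2$ for large $R$ and $j$. The argument of $c_j$ then varies by $O(e^{-\theta R/2})$ on $[R,\infty)$. Hence
\[
\chi(\theta_j)=e^{\theta_jR}-\omega_{\theta_j}(R)+O(e^{-\theta R/2}).
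\]
Let $j\to\infty$ and then $R\to\infty$. We obtain $\chi(\theta_j)\to\chi(\theta)$ along a subsequence, which proves continuity.
\end{proof}

\subsection{Matching, proof of Theorem \ref{thmasymp}}
Put $\theta_\pm=\alpha_\pm/\pi$, where $\alpha_-$ is the angle at $x=0$, and let $\theta=\min\{\theta_-,\theta_+\}$. The function $\arg g$ is bounded and harmonic on $S$. It vanishes at $t=0$, and it tends to $-\alpha_-$ along $t=-\pi$ as $s\to-\infty$. So $\arg g-\theta_-t\to0$ as $s\to-\infty$, uniformly in $t$. By reflection,
\begin{equation}\label{lindelof}
g(\sigma+\zeta)/g(\sigma)\to e^{\theta_-\zeta}\qquad(\sigma\to-\infty),
\end{equation}
locally uniformly on $\tilde S$. In particular $w/g$ and $w'/w$ tend to $\theta_-$ as $s\to-\infty$. The mirror statements hold for $L-g$. Hence $w\ge d/C$ on $\R$, where $d=\min\{g,L-g\}$.

Normalize the transplanted eigenfunction by $\sup|u_n|=1$. Let $q_n=\lambda_ng$, and let $c_n$ and $\omega_n$ be the amplitude and the Pr\"ufer angle of $u_n$. For large $n$ define $\sigma_n^\pm$ by $\lambda_ng(\sigma_n^-)=1=\lambda_n(L-g(\sigma_n^+))$, and put
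\begin{gather*}
q_n^-(\zeta)=q_n(\sigma_n^-+\zeta),\qquad q_n^+(\zeta)=\lambda_nL-q_n(\sigma_n^+-\zeta),\\
u_n^\pm(s,t)=u_n(\sigma_n^\pm\mp s,t).
\end{gather*}
By \eqref{lindelof} and the limits of $w'/w$, both sequences satisfy the hypotheses of Lemma \ref{leminner}. So every subsequence has a further subsequence along which $u_n^\pm\to m_\pm V_{\theta_\pm}$. It suffices to prove \eqref{FKformula} along the latter.

Fix a large $R$ and let $I_n=[\sigma_n^-+R,\sigma_n^+-R]$. For large $n$ we have $\lambda_nd\ge\frac12e^{\theta R}$ on $I_n$. Substituting $x=g(s)$, we find
\[
\int_{I_n}\frac{ds}{q_n'}\le C\int_{g(I_n)}\frac{dx}{\lambda_n\min\{x,L-x\}^2}\le Ce^{-\theta R}.
\]
By Lemma \ref{lemouter},
\begin{equation}\label{osc}
|c_n(s)-c_n(s')|\le Ce^{-\theta R}\qquad(s,s'\in I_n).
\end{equation}

At the endpoints of $I_n$, the modulus $|c_n|$ converges as $n\to\infty$, and the limits tend to $|m_\mp|$ at the left and right endpoint respectively as $R\to\infty$. So \eqref{osc} gives $|m_-|=|m_+|$. If both were zero, then \eqref{osc} and Lemma \ref{leminner} would give $u_n(s)\to0$ uniformly on $\R$, contradicting \eqref{maxprinc}. Thus $m_\pm\ne0$. Now \eqref{osc} shows that $q_n-\omega_n$, which is a continuous argument of $\pm c_n$, varies by $O(e^{-\theta R})$ on $I_n$.

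The Pr\"ufer angle of $u_n^-$ is $\omega_n^-(s)=\omega_n(\sigma_n^-+s)$. By Theorem \ref{thmsimple}, $|\omega_n-n\pi|<\pi/2$ to the right of the last zero of $u_n$. Therefore the Pr\"ufer angle of $u_n^+$ is
\[
\omega_n^+(s)=n\pi-\omega_n(\sigma_n^+-s).
\]
Comparing the values of $q_n-\omega_n$ at the endpoints of $I_n$, we obtain
\[
\lambda_nL-n\pi=(q_n^--\omega_n^-)(R)+(q_n^+-\omega_n^+)(R)+O(e^{-\theta R}).
\]
Let $n\to\infty$ and then $R\to\infty$. By Lemmas \ref{leminner} and \ref{lemchi}, the right side tends to $\chi_{\alpha_-}+\chi_{\alpha_+}$. This is \eqref{FKformula}. \qed

\section{Channels of variable depth}\label{secchannel}

It remains to prove Theorem \ref{thmchannel}. By symmetry we may assume $a_-=b_-=0$. Taking real and imaginary parts, we may also assume that $u$ is real.

In the left half strip, separation of variables expresses $u$ as a sum of the modes
\[
e^{\mu_jx}\cos\mu_j(y+h_-),\qquad \mu_j\tan\mu_jh_-=-\lambda,\qquad (j-\tfrac12)\pi<\mu_jh_-<j\pi\quad(j\geq1).
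\]
Hence $u=O(e^{\mu_1x})$ as $x\to-\infty$.

The function $\im g^{-1}$ is bounded and harmonic on $W$. It equals $0$ on $F$ and $-\pi$ on $\Gamma$. Separating variables in the two half strips gives
\[
g^{-1}(z)=\frac{\pi z}{h_\pm}+\text{const}+O(e^{-\pi|x|/h_\pm}),\qquad x\to\pm\infty .
\]
So $g'$ is bounded on $\R$. The transplanted solution is bounded on $S$, and
\[
u\circ g=O(e^{\delta s})\quad(s\to-\infty),\qquad \delta=\frac{\mu_1h_-}{\pi}>\frac12 .
\]
Proposition \ref{propkey}(1), with $q=\lambda g$, gives $u\equiv0$.

A trapped mode has $a_\pm=b_\pm=0$, and a totally reflected wave has both amplitudes equal to zero in one end. So neither exists. Finally, the difference of two solutions of the same scattering problem is outgoing in both ends. By Green's formula the flux $\im\int\bar u\,u_x\,dy$ has the same value in the two half strips, whereas outgoing waves give it opposite signs. So both outgoing amplitudes vanish, and the difference is zero. \qed

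\end{document}
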